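\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Hae}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Quantum Coloring Gives a Nearly Maximal Entanglement Advantage in Zero-Error Channel Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct classical channels with $n$ inputs whose zero-error capacity is $o(\log n)$ bits per use, even with arbitrarily long block codes, but which transmit $(1-o(1))\log n$ bits without error in a single use when entanglement is available. The ratio of entanglement-assisted to unassisted Shannon capacity can therefore be $n^{1-o(1)}$, where the exponent $1$ is optimal. The largest exponent known before was below $0.19$. The channels come from explicit graphs whose quantum chromatic number and Haemers bound are both subpolynomial in the number of vertices. We further show that, for every $\eps>0$, a channel can have one-shot capacity bounded by a constant depending on $\eps$, Shannon capacity at most $n^{\eps}$, and entanglement-assisted one-shot capacity at least $n^{1-\eps}$.
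\end{abstract}

\section{Introduction}

We determine, up to a factor $n^{o(1)}$, how much entanglement can multiply the zero-error capacity of a classical channel with $n$ inputs.

Zero-error communication over a channel depends only on its confusability graph $G$ \cite{Shannon}. We write $c_0(G)$ for the number of messages that can be sent in one use and $\Theta(G)$ for the Shannon capacity, so that $\log\Theta(G)$ is the best asymptotic rate. The entanglement-assisted versions are $c_0^*(G)$ and $\Theta^*(G)$. All four numbers lie between $1$ and $n$.

Cubitt, Leung, Matthews and Winter \cite{CLMW} used Kochen-Specker (KS) sets to show that $c_0^*$ can exceed $c_0$. Man\v{c}inska, Scarpa and Severini \cite{MSS} introduced projective KS sets and proved that any gap between the chromatic number and the quantum chromatic number yields such a channel. Applied to the Hadamard graph $\Omega_m$, their construction gives graphs $\Omega_m\square K_m$ for which $c_0^*/c_0$ is exponential in $m$. In terms of the number of inputs $n=m2^m$, this ratio is eventually below $n^{0.19}$, since the vectors with fewer than $m/4$ negative entries are independent in $\Omega_m$. Recently, Ciardo and Mottet \cite{CM} found graphs with quantum chromatic number $3$ and arbitrarily large chromatic number. Through \cite{MSS} these also give one-shot separations, but a large chromatic number does not by itself bound the Shannon capacity.

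Asymptotic separations are harder to obtain, because all block codes have to be ruled out. The first ones are due to Leung, Man\v{c}inska, Matthews, Ozols and Roy \cite{LMMOR}. Bri\"et, Buhrman and Gijswijt \cite{BBG} reached $\Theta^*/\Theta\approx n^{0.187}$ using Hadamard matrices of suitable orders, and Bri\"et, Buhrman, Laurent, Piovesan and Scarpa \cite{BBLPS} gave an unconditional infinite family of the same kind. To our knowledge, no exponent of $0.19$ or more has been obtained. In these families the rates $\log\Theta^*$ and $\log\Theta$ also stay within a constant factor of each other. The Lov\'asz number $\vartheta$ bounds $\Theta^*$ from above \cite{Beigi,DSW}, and Linz \cite{Linz} showed that $\vartheta/\Theta$ can be as large as $n^{1-\eps}$. This does not provide a protocol, and Li \cite{Li} has shown that $\Theta^*$ can be strictly smaller than $\vartheta$.

\subsection{Our contribution}

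We show that entanglement can make an almost useless channel almost noiseless.
\begin{enumerate}
\item In Section \ref{sec:graphs}, we construct explicit graphs on $N$ vertices whose quantum chromatic number and Shannon capacity are both $N^{o(1)}$ (Theorem \ref{thm:graphs}). Their chromatic number is $N^{1-o(1)}$.
\item In Section \ref{sec:sep}, we derive explicit $n$-vertex graphs with
\[
\Theta(G)\le n^{o(1)}\qquad\text{and}\qquad c_0^*(G)=\Theta^*(G)\ge n^{1-o(1)}
\]
(Theorem \ref{thm:main}). This raises the exponents in \cite{MSS} and \cite{BBG} to the optimal value $1$. It also makes the ratio of the two rates unbounded.
\item In Section \ref{sec:bounded}, we show that for every $\eps>0$ and all large $n$ there is an $n$-vertex graph with $c_0\le r(\eps)$, $\Theta\le n^\eps$ and $c_0^*\ge n^{1-\eps}$ (Theorem \ref{thm:bounded}).
\end{enumerate}

The general plan is that of \cite{LMMOR,BBG,BBLPS}: a complex orthogonal representation supplies the protocol, and Haemers' bound \cite{Haemers} in positive characteristic limits the classical codes. Our rank estimates use the polynomial method of Frankl and Wilson \cite{FW}, with prime power moduli as in \cite{BBR,BBLPS}; see also Alon \cite{Alon}. The last step of \cite{MSS} converts colorings into channels. The constant bound on $c_0$ comes from randomized graph products, in the manner of \cite{BS,Feige,AS}.

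The new ingredient is a graph operation that halves the exponent of the Haemers bound and barely changes the exponent of the orthogonal representation. It rests on a parity argument. Take words of length $2L-1$ over an ordered alphabet, where $L$ is a power of $3$. A polynomial of degree less than $L$ over $\F_3$ vanishes at all nonzero Hamming distances other than $L$, and this accounts for the halving. Since $L$ is odd, two words at distance $L$ cannot have equally many positions where the first is larger and where the second is larger. We encode this imbalance as the imaginary part of an inner product. A low power of that inner product has nonpositive real part, and it can then be cancelled exactly. The operation applies to any graph on binary strings, so it can be iterated.

Logarithms are to base $2$, graphs are finite and simple, and $[q]=\{1,\dots,q\}$.

\section{Zero-error channel capacity}\label{sec:zec}

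Two inputs of a channel are adjacent in its \emph{confusability graph} if they can produce the same output. Every graph arises in this way. The one-shot capacity $c_0(G)$ is the independence number $\alpha(G)$. The number $c_0^*(G)$ is the largest number of messages that can be sent without error in one use when sender and receiver share a finite-dimensional entangled state; it depends only on $G$ \cite{CLMW}. With $\boxtimes$ denoting the strong product,
\[
\Theta(G)=\lim_{m\to\infty}c_0(G^{\boxtimes m})^{1/m},\qquad
\Theta^*(G)=\lim_{m\to\infty}c_0^*(G^{\boxtimes m})^{1/m}.
\]
We have $c_0\le\Theta$ and $c_0^*\le\Theta^*$.

Our protocols all have the following form.

\begin{defn}[Projective code]
A \emph{projective $q$-code} for $G$ is a partition of $V(G)$ into $q$ cliques, together with orthogonal projectors $P_v$, $v\in V(G)$, on a common nonzero finite-dimensional space, such that $P_vP_w=0$ for every edge $vw$ and the projectors in each of the $q$ cliques sum to $I$. Zero projectors are allowed.
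\end{defn}

\begin{lem}[\cite{MSS}]\label{lem:code}
If $G$ has a projective $q$-code, then $c_0^*(G)=\Theta^*(G)=q$.
\end{lem}

\begin{proof}
The bound $c_0^*(G)\ge q$ is \cite[Lemma 6]{MSS}. To send the $j$-th message, the sender measures her half of a maximally entangled state with the projectors of the $j$-th clique and transmits the outcome. Conversely, $\Theta^*(G)\le\vartheta(G)$ \cite{Beigi,DSW}, and $\vartheta(G)$ is at most the number of cliques in any cover of $V(G)$ \cite{Lovasz}.
\end{proof}

For the classical upper bounds we work over $\F_3$.

\begin{defn}[Haemers bound]
A matrix $M\in\F_3^{V(G)\times V(G)}$ \emph{fits} $G$ if $M(x,x)=1$ for all $x$, and $M(x,y)=0$ whenever $x,y$ are distinct and nonadjacent. We write $\Hae(G)$ for the least rank of such a matrix.
\end{defn}

\begin{lem}[\cite{Haemers}]\label{lem:haemers}
For every graph $G$, we have $c_0(G)\le\Theta(G)\le\Hae(G)$.
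\end{lem}

\begin{proof}
If $M$ fits $G$, then $M^{\otimes m}$ restricted to an independent set of $G^{\boxtimes m}$ is an identity matrix. The set therefore has at most $(\operatorname{rank}M)^m$ elements.
\end{proof}

\subsection{Testing divisibility with low rank}

The next lemma is the form of the polynomial method \cite{FW,BBR} that we need. Recall that rank is subadditive under sums and submultiplicative under entrywise products.

\begin{lem}\label{lem:rank}
Let $V$ be a finite nonempty set, let $t\ge1$, and let $Q$ be a power of $3$.
\begin{enumerate}
\item Let $\varphi:V\times V\to\Z$. Consider the matrix over $\F_3$, indexed by $x,y\in V^t$, whose entry is $1$ if $Q$ divides $\sum_j\varphi(x_j,y_j)$ and $0$ otherwise. Its rank is at most $2^t|V|^{Q-1}$.
\item Let $M\in\F_3^{V\times V}$ have rank $\rho\ge1$. There is a matrix $F$ over $\F_3$, indexed by $V^t$ and of rank at most $2^t\rho^{Q-1}$, with the following property. Whenever $M(x_j,y_j)\in\{0,1\}$ for all $j$, the entry $F(x,y)$ is $1$ if $Q$ divides $|\{j:M(x_j,y_j)=0\}|$, and is $0$ otherwise.
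\end{enumerate}
\end{lem}

\begin{proof}
We work in the power series ring $\F_3[[X]]$, and write $[X^k]f$ for the coefficient of $X^k$ in $f$. Since $(1+X)^Q=1+X^Q$, the coefficient $[X^{Q-1}](1+X)^{s-1}$ depends only on the residue of the integer $s$ modulo $Q$. Taking $1\le s\le Q$ shows that
\begin{equation}\label{eq:lucas}
[X^{Q-1}](1+X)^{s-1}=
\begin{cases}1&\text{if }Q\mid s,\\0&\text{otherwise.}\end{cases}
\end{equation}

For the first part, write $(1+X)^{\varphi(a,a')}=1+Xg_{a,a'}(X)$. By \eqref{eq:lucas}, the $(x,y)$ entry is
\[
[X^{Q-1}]\,(1+X)^{-1}\prod_{j=1}^t\bigl(1+Xg_{x_j,y_j}\bigr)
=\sum_{J\subseteq[t],\ |J|<Q}[X^{Q-1-|J|}]\,(1+X)^{-1}\prod_{j\in J}g_{x_j,y_j}.
\]
The summand for $J$ depends only on the coordinates of $x$ and $y$ in $J$, so it defines a matrix of rank at most $|V|^{|J|}$. There are at most $2^t$ summands.

For the second part, put
\[
F(x,y)=[X^{Q-1}]\,(1+X)^{-1}\prod_{j=1}^t\bigl(1+X-X\,M(x_j,y_j)\bigr).
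\]
The $j$-th factor is $1+X$ if $M(x_j,y_j)=0$ and is $1$ if $M(x_j,y_j)=1$, so \eqref{eq:lucas} gives the stated values. Each entry of $M$ in the product comes with a factor $X$. Hence $F$ is a linear combination of the matrices $\prod_{j\in J}M(x_j,y_j)$ with $|J|<Q$, and each of these has rank at most $\rho^{|J|}$.
\end{proof}

\section{Quantum chromatic number}\label{sec:qcn}

A \emph{quantum $c$-coloring} of $G$ is a family of projective measurements $\{P^x_\gamma\}_{\gamma\in[c]}$, one for each vertex $x$, such that $P^x_\gamma P^y_\gamma=0$ for every edge $xy$ and every $\gamma$. The \emph{quantum chromatic number} $\chi_q(G)$ is the least $c$ for which one exists. This agrees with the definition through the coloring game \cite{CMNSW}. We obtain colorings from vectors whose entries have modulus one.

\begin{defn}[Flat kernel]
A function $A:V\times V\to\C$ is a \emph{flat kernel of dimension $d$} if there are vectors $u_x\in\C^d$, all of whose entries have modulus one, such that $A(x,y)=\langle u_x,u_y\rangle=\sum_z\overline{u_x(z)}u_y(z)$. We write $\xi'(G)$ for the least dimension of a flat kernel on $V(G)$ that vanishes on all edges.
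\end{defn}

\begin{lem}[\cite{CMNSW}]\label{lem:flat}
For every graph $G$, we have $\chi_q(G)\le\xi'(G)$.
\end{lem}

\begin{proof}
Let the vectors $u_x\in\C^d$ attain $\xi'(G)$, and let $P^x_\gamma$ project onto the vector $\bigl(e^{2\pi\ii\gamma z/d}u_x(z)\bigr)_{z\in[d]}$. For fixed $x$, these $d$ vectors form an orthogonal basis. For fixed $\gamma$, the vectors belonging to $x$ and $y$ have inner product $\langle u_x,u_y\rangle$, which is zero on edges.
\end{proof}

Let $A$ and $A'$ be flat kernels of dimensions $d$ and $d'$. By concatenating, tensoring and conjugating vectors, we see that $A+A'$, the pointwise product $AA'$, and $\overline A$ are flat kernels of dimensions $d+d'$, $dd'$ and $d$. A positive integer constant $e$ is a flat kernel of dimension $e$. Nonnegative integer combinations of flat kernels were used for Hamming graphs in \cite{CFHYZ}. We use them to cancel a single nonreal value.

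\begin{lem}\label{lem:cancel}
Let $A$ be a flat kernel of dimension $D$ and let $s\ge1$. Let $w\in\Z[\ii]$ satisfy
\[
0<|w|\le D,\qquad \re w\ge0,\qquad \im w\ge|w|/s.
\]
Then there is a flat kernel of dimension at most $4D^{3s}$ that vanishes at every pair $(x,y)$ with $A(x,y)\in\{w,\overline w\}$.
\end{lem}

\begin{proof}
The argument $\theta$ of $w$ lies in $(0,\pi/2]$, and $\theta\ge\sin\theta\ge1/s$. Let $m=\lceil\pi/(2\theta)\rceil$. Then $m\le\pi s/2+1\le3s$ and $\pi/2\le m\theta\le\pi$. It follows that $e=-2\re(w^m)$ is an integer with $0\le e\le2D^m$. The flat kernel $A^m+\overline A^{\,m}+e$ has dimension $2D^m+e\le4D^m$, and it vanishes at the required pairs.
\end{proof}

\subsection{A kernel that compares strings}

The following kernel comes from the standard way of comparing two binary strings at their first difference. For $a,a'\in\{0,1\}^b$, define
\begin{equation}\label{eq:beta}
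\beta(a,a')=
\begin{cases}
b&\text{if }a=a',\\
\ell-1+(a'_\ell-a_\ell)\,\ii&\text{if $a$ and $a'$ first differ in position $\ell$.}
\end{cases}
\end{equation}
Note that $\im\beta(a,a')=\pm1$ whenever $a\ne a'$.

\begin{lem}\label{lem:beta}
The function $2^b\beta$ is a flat kernel of dimension $b2^b$. In particular, $|\beta|\le b$.
\end{lem}

\begin{proof}
Index the coordinates by $(\ell,z)\in[b]\times\{0,1\}^b$, and put
\[
u_a(\ell,z)=\ii^{\,a_\ell}(-1)^{z_1a_1+\dots+z_{\ell-1}a_{\ell-1}}.
\]
For fixed $\ell$, the sum of $\overline{u_a(\ell,z)}u_{a'}(\ell,z)$ over $z$ equals $2^b\,\ii^{\,a'_\ell-a_\ell}$ if $a$ and $a'$ agree before position $\ell$, and equals $0$ otherwise. Summing over $\ell$ gives $2^b\beta(a,a')$.
\end{proof}

\section{Graphs with small quantum chromatic number and small Shannon capacity}\label{sec:graphs}

In this section we define the operation described in the introduction, bound its effect on $\Hae$ and $\xi'$, and then iterate it.

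Let $G$ be a graph with vertex set $V=\{0,1\}^b$, where $b\ge2^{11}$. Let $K$ be the power of $3$ with $b\le K<3b$, and set
\[
P=K^5,\qquad L=K^6,\qquad t=2L-1.
\]
For $x,y\in V^t$, let
\[
\dist(x,y)=|\{j\in[t]:x_j\ne y_j\}|,\qquad Z(x,y)=\sum_{j=1}^t\beta(x_j,y_j).
\]
By \eqref{eq:beta} and Lemma \ref{lem:beta}, the number $Z(x,y)$ is a Gaussian integer with $\re Z(x,y)\ge0$ and $|Z(x,y)|\le tb$. Moreover, $Z(x,x)=tb$ and $Z(y,x)=\overline{Z(x,y)}$.

\begin{defn}\label{def:plus}
The graph $G^+$ has vertex set $V^t=\{0,1\}^{tb}$. Two vertices $x,y$ are adjacent if at least one of the following holds:
\begin{enumerate}
\item[(E1)] $x_j$ and $y_j$ are adjacent in $G$ for some $j\in[t]$;
\item[(E2)] $\dist(x,y)=L$, $\ \re Z(x,y)\equiv tb\pmod P$, and $\im Z(x,y)\equiv0\pmod P$.
\end{enumerate}
\end{defn}

Both conditions are symmetric in $x$ and $y$, and both fail when $x=y$. We begin with the classical side.

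\begin{lem}[The Haemers exponent is halved]\label{lem:halve}
We have $\Hae(G^+)\le\bigl(16\sqrt{\Hae(G)}\bigr)^t$.
\end{lem}

\begin{proof}
Let $M$ fit $G$ with rank $\Hae(G)$. Let $F$ be the matrix given by the second part of Lemma \ref{lem:rank} with $Q=L$. Let $R$ and $S$ be the matrices from the first part with $Q=P$, for $\varphi=b-\re\beta$ and $\varphi=\im\beta$ respectively. Thus $R$ and $S$ are the indicators of the two congruences in (E2). We claim that
\[
M^+(x,y)=F(x,y)R(x,y)S(x,y)
\]
fits $G^+$.

All three factors equal $1$ on the diagonal. Now let $x$ and $y$ be distinct and nonadjacent. Since (E1) fails, in every position $j$ the letters $x_j,y_j$ are either equal, or distinct and nonadjacent. So $M(x_j,y_j)$ is $1$ when $x_j=y_j$ and is $0$ otherwise. Consequently $F(x,y)=0$ unless $L$ divides $\dist(x,y)$. As $1\le\dist(x,y)\le2L-1$, the only case left is $\dist(x,y)=L$. In that case one of the two congruences fails, because (E2) does not hold, and so $R(x,y)S(x,y)=0$. This proves the claim.

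By Lemma \ref{lem:rank},
\[
\operatorname{rank}M^+\le 2^t\,\Hae(G)^{L-1}\cdot\bigl(2^t\,2^{b(P-1)}\bigr)^2.
\]
The bound follows from $L-1\le t/2$ and $2b(P-1)\le2L-2b\le t$.
\end{proof}

The quantum side is where we use that $L$ is odd.

\begin{lem}[The flat dimension stays small]\label{lem:stay}
We have $\xi'(G^+)\le\bigl(2^{39}\,\xi'(G)\bigr)^t$.
\end{lem}

\begin{proof}
Let $A_0$ be a flat kernel of dimension $\xi'(G)$ that vanishes on the edges of $G$. Then $\prod_jA_0(x_j,y_j)$ is a flat kernel of dimension $\xi'(G)^t$ that vanishes on all pairs satisfying (E1). It suffices to multiply it by a flat kernel of dimension at most $2^{39t}$ that vanishes on all pairs satisfying (E2).

Let $(x,y)$ satisfy (E2). By \eqref{eq:beta}, the number $\im Z(x,y)$ is a sum of exactly $L$ terms, each equal to $\pm1$. It is therefore odd, and in particular nonzero. It is also a multiple of $P$, so
\begin{equation}\label{eq:im}
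P\le|\im Z(x,y)|\le L.
\end{equation}
Let $W$ be the set of values with positive imaginary part that $Z$ takes on pairs satisfying (E2). On every such pair, $Z$ or $\overline Z$ belongs to $W$. The imaginary parts of elements of $W$ take at most $L/P=K$ values. Their real parts lie in $[0,tb]$ and in one residue class modulo $P$. Since $tb\le2K^7$, there are at most $2K^2+1\le3K^2$ possible real parts. Hence $|W|\le3K^3$.

By Lemma \ref{lem:beta}, the function $A=2^bZ$ is a flat kernel of dimension
\[
D=tb2^b\le2K^7\,2^K\le2^{2K},
\]
where the last inequality uses $K\ge2^{11}$. Let $\zeta\in W$ and $w=2^b\zeta$. Then $w\in\Z[\ii]$, $\re w\ge0$ and $0<|w|\le D$. By \eqref{eq:im},
\[
\frac{\im w}{|w|}\ge\frac{P}{tb}\ge\frac1{2K^2}.
\]
Lemma \ref{lem:cancel}, with $s=2K^2$, gives a flat kernel that vanishes wherever $Z\in\{\zeta,\overline\zeta\}$. Its dimension is at most
\[
4D^{6K^2}\le2^{2+12K^3}\le2^{13K^3}.
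\]
The product of these kernels over all $\zeta\in W$ vanishes on every pair satisfying (E2). Its dimension is at most $2^{39K^6}\le2^{39t}$.
\end{proof}

We can now iterate. For an integer $k\ge11$, let $\Gamma_k$ be the graph obtained from the edgeless graph on $\{0,1\}^{2^k}$ by applying the operation $G\mapsto G^+$ exactly $k$ times.

\begin{thm}\label{thm:graphs}
Let $k\ge11$ and let $N$ be the number of vertices of $\Gamma_k$. Then $\log N$ is a multiple of $2^k$, we have $k\le\log\log N\le k8^k$, and
\[
\Theta(\Gamma_k)\le\Hae(\Gamma_k)\le N^{9/2^k},\qquad
\chi_q(\Gamma_k)\le\xi'(\Gamma_k)\le N^{78/2^k}.
\]
\end{thm}

\begin{proof}
Let $G_0,\dots,G_k=\Gamma_k$ be the successive graphs, and let $\{0,1\}^{b_j}$ be the vertex set of $G_j$. Then $b_0=2^k$ and $b_{j+1}=t_jb_j$, where $2\le t_j\le2(3b_j)^6$. Since $b_j\ge2^{11}>2\cdot3^6$, we get $2b_j\le b_{j+1}\le b_j^8$. This gives the claims about $\log N=b_k$, and also $\sum_j1/b_j\le2/2^k$.

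Put $h_j=\log\Hae(G_j)/b_j$ and $\delta_j=\log\xi'(G_j)/b_j$. For the edgeless graph, $h_0=1$ and $\delta_0=0$. Lemmas \ref{lem:halve} and \ref{lem:stay} give
\[
h_{j+1}\le\frac{h_j}2+\frac4{b_j},\qquad \delta_{j+1}\le\delta_j+\frac{39}{b_j}.
\]
Therefore $h_k\le2^{-k}+8\cdot2^{-k}$ and $\delta_k\le78\cdot2^{-k}$. The bounds on $\Theta$ and $\chi_q$ follow from Lemmas \ref{lem:haemers} and \ref{lem:flat}.
\end{proof}

The same graphs give nearly maximal gaps for coloring and for zero-error source coding. The \emph{Witsenhausen rate} of $G$ is $R(G)=\lim_{m}\frac1m\log\chi(G^{\boxtimes m})$. Its entangled version $R^*(G)$ is defined in \cite{BBLPS}. It is at most the logarithm of the entangled chromatic number of that paper, which in turn is at most $\chi_q(G)$.

\begin{cor}\label{cor:coloring}
As $k\to\infty$, the $N$-vertex graphs $\Gamma_k$ satisfy
\[
\frac{\chi(\Gamma_k)}{\chi_q(\Gamma_k)}=N^{1-o(1)},\qquad R(\Gamma_k)=(1-o(1))\log N,\qquad R^*(\Gamma_k)=o(\log N).
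\]
\end{cor}

\begin{proof}
For every $m\ge1$, we have $N^m\ge\chi(\Gamma_k^{\boxtimes m})\ge N^m/\alpha(\Gamma_k^{\boxtimes m})\ge(N/\Hae(\Gamma_k))^m$. Now apply Theorem \ref{thm:graphs}.
\end{proof}

\section{From quantum colorings to channels}\label{sec:sep}

We now apply the construction of \cite{MSS}. The Cartesian product $G\square K_c$ has vertex set $V(G)\times[c]$. Two distinct vertices $(x,\gamma)$ and $(y,\gamma')$ are adjacent if $x=y$, or if $\gamma=\gamma'$ and $xy$ is an edge of $G$. The first part of the next lemma is the argument of \cite[Lemma 15]{MSS}. The second part replaces the one-shot bound used there by one that holds for all block lengths.

\begin{lem}\label{lem:box}
Let $G$ have $N$ vertices and let $c\ge\chi_q(G)$ be an integer. Then:
\begin{enumerate}
\item $G\square K_c$ has a projective $N$-code whose cliques are the sets $\{x\}\times[c]$;
\item $\Hae(G\square K_c)\le c\,\Hae(G)$.
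\end{enumerate}
\end{lem}

\begin{proof}
Take a quantum $c$-coloring, padded with zero projectors if necessary, and assign $P^x_\gamma$ to the vertex $(x,\gamma)$. This is the required code. If $M$ fits $G$, then $M\otimes I_c$ fits $G\square K_c$.
\end{proof}

Together with Theorem \ref{thm:graphs}, this gives our main result.

\begin{thm}\label{thm:main}
Let $k\ge11$ and $\eta=87/2^k$. Let $N$ be the number of vertices of $\Gamma_k$ and let $c=N^{78/2^k}$. The graph $B_k=\Gamma_k\square K_c$ has $n=Nc$ vertices and satisfies:
\begin{enumerate}
\item $c_0(B_k)\le\Theta(B_k)\le\Hae(B_k)\le N^\eta\le n^{\eta}$;
\item $c_0^*(B_k)=\Theta^*(B_k)=N\ge n^{1-\eta}$.
\end{enumerate}
Moreover, $\eta\le87(\log\log n)^{-1/4}$. In particular, both $\Theta^*(B_k)/\Theta(B_k)$ and $c_0^*(B_k)/c_0(B_k)$ are $n^{1-o(1)}$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:graphs}, the number $c$ is an integer and $c\ge\chi_q(\Gamma_k)$. Lemma \ref{lem:box} gives $\Hae(B_k)\le N^{(78+9)/2^k}=N^\eta$, and the first item follows from Lemma \ref{lem:haemers}. Lemmas \ref{lem:box} and \ref{lem:code} give $c_0^*(B_k)=\Theta^*(B_k)=N$. Also $N=n/c\ge n^{1-\eta}$, since $c\le n^\eta$.

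Finally, $n\le N^2$, so $\log\log n\le k8^k+1\le16^k$. Hence $2^{-k}\le(\log\log n)^{-1/4}$.
\end{proof}

Neither ratio can exceed $n$ for an $n$-vertex graph, so the exponent in Theorem \ref{thm:main} cannot be improved.

\subsection{Bounded one-shot capacity}\label{sec:bounded}

We next reduce the one-shot classical capacity to a constant while keeping the other two bounds. We sample from a graph power as in \cite{BS,Feige,AS}, but we sample whole measurements instead of single vertices, so that the protocol survives.

\begin{thm}\label{thm:bounded}
For every $\eps>0$ there are integers $r$ and $n_0$ such that, for every $n\ge n_0$, some graph $G$ on $n$ vertices satisfies
\[
c_0(G)\le r,\qquad \Theta(G)\le n^\eps,\qquad c_0^*(G)=\Theta^*(G)\ge n^{1-\eps}.
\]
\end{thm}

\begin{proof}
We may assume $\eps<1$. Fix $k\ge11$ such that $\eta=87/2^k\le\eps/3$. Let $B=B_k$, $N$ and $c$ be as in Theorem \ref{thm:main}, and let $V=V(\Gamma_k)$. Then $c\le N^\eta$ and $\alpha(B)\le\Hae(B)\le N^\eta$. Put $r=\lceil N/\eta\rceil$. Given $n\ge N$, let $m\ge1$ be the integer with $N^m\le n<N^{m+1}$.

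\emph{The power.} Let $B^{\vee m}$ be the graph on $V(B)^m$ in which two tuples are adjacent if they are adjacent in at least one coordinate. For $x\in V^m$, the set
\[
C_x=\bigl\{((x_1,\gamma_1),\dots,(x_m,\gamma_m)):\gamma\in[c]^m\bigr\}
\]
is a clique of size $c^m$. Assign to its elements the projectors $P^{x_1}_{\gamma_1}\otimes\dots\otimes P^{x_m}_{\gamma_m}$, with the factors taken from Lemma \ref{lem:box}. They sum to $I$ on each $C_x$, and adjacent vertices receive orthogonal projectors. Two distinct nonadjacent tuples are distinct and nonadjacent in some coordinate. So if $M$ fits $B$, then $M^{\otimes m}$ fits $B^{\vee m}$. Thus every induced subgraph of $B^{\vee m}$ has Haemers bound at most $N^{\eta m}\le n^\eta$.

\emph{The sample.} Call $S_1\times\dots\times S_m\subseteq V^m$ a \emph{box} if $|S_j|\le N^\eta$ for all $j$. There are at most $2^{Nm}$ boxes. Draw $q=\lfloor N^{(1-2\eta)m}\rfloor$ points of $V^m$, uniformly and independently. The probability that some box receives more than $r$ of the draws is at most
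\[
2^{Nm}\,q^{r+1}\,N^{-(1-\eta)m(r+1)}\le\bigl(2^NN^{-\eta(r+1)}\bigr)^m<1.
\]
Fix an outcome in which this does not happen, and let $Y$ be the set of points drawn. Every singleton is a box, so $q/r\le|Y|\le q$.

Let $G'$ be the subgraph of $B^{\vee m}$ induced by $\bigcup_{x\in Y}C_x$. It has a projective $|Y|$-code, and it has at most $qc^m\le N^m\le n$ vertices. Let $J$ be an independent set in $G'$. In each coordinate, the projection of $J$ is independent in $B$ and so has at most $N^\eta$ elements. Hence the points $x\in Y$ for which $C_x$ meets $J$ all lie in one box, and there are at most $r$ of them. Since $J$ contains at most one vertex of each clique, $|J|\le r$.

\emph{Padding.} Obtain $G$ from $G'$ by adding vertices adjacent to all other vertices until there are $n$ in total. The independence number does not change. Neither does the Haemers bound, because a fitting matrix extends to a new vertex by repeating the row and column of an old one. The projective code extends by placing the new vertices in one of the cliques with zero projectors. Therefore $c_0(G)\le r$ and $\Theta(G)\le n^\eta\le n^\eps$. By Lemma \ref{lem:code},
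\[
c_0^*(G)=\Theta^*(G)=|Y|\ge\frac{N^{(1-2\eta)m}}{2r}\ge\frac{n^{1-2\eta}}{2rN}.
\]
The numbers $r$ and $N$ depend only on $\eps$, so the right-hand side is at least $n^{1-3\eta}\ge n^{1-\eps}$ for all large $n$.
\end{proof}

For large $n$, the measurements in this proof form a projective KS set in the sense of \cite{MSS}, and they do so in a strong way. There are at least $n^{1-\eps}$ of them, each with at most $n^\eps$ outcomes. If one projector is chosen from each of any $r+1$ of these measurements, then two of the chosen projectors are orthogonal.

\section{Conclusions and open questions}

We constructed graphs whose quantum chromatic number and Haemers bound are simultaneously subpolynomial. They show that the largest factor by which entanglement can increase the zero-error capacity of an $n$-input classical channel is $n^{1-o(1)}$, both for a single use and asymptotically. The protocols need only one channel use, a maximally entangled state and projective measurements. The graphs are extremely large, and we have not tried to optimize the constants.

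We end with some questions.
\begin{enumerate}
\item Theorem \ref{thm:main} gives a ratio $\Theta^*/\Theta$ of at least $n^{1-O((\log\log n)^{-1/4})}$ for infinitely many $n$. What is the correct order of the $o(1)$ term in the exponent?
\item Can $\Theta(G)$ be polylogarithmic in $n$ while $\Theta^*(G)\ge n^{1-\eps}$?
\item How small can $r$ be, as a function of $\eps$, in Theorem \ref{thm:bounded}? Can the graphs in that theorem be made explicit?
\end{enumerate}

\end{document}
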